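# Stability is not open in any symplectic manifold of dimension at least six

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cieliebak, Frauenfelder and Paternain found a stable hypersurface, in one particular symplectic 6-manifold, near which the unstable hypersurfaces contain an open dense set. We construct such hypersurfaces in every symplectic manifold of dimension at least six, by a modification inside an arbitrarily small ball. It follows that in these dimensions stable hypersurfaces are not $C^2$-dense in any isotopy class. Our examples also cannot be approximated by nondegenerate stable hypersurfaces. In dimension four, no stable hypersurface has a neighbourhood of the Cieliebak–Frauenfelder–Paternain type.

## 1. Results

Hypersurfaces $\Sigma$ in a symplectic manifold $(W,\Omega)$ are smooth, closed, embedded and coorientable. We write $\omega=\Omega|_\Sigma$, and $X$ denotes a vector field spanning $\ker\omega$.

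The hypersurface is *stable* if it has a *stabilizing form*, that is, a 1-form $\lambda$ with $\lambda(X)>0$ and $i_Xd\lambda=0$. An isotopy is *stable* if it carries a smooth family of stabilizing forms. A point is a *contact point* if some stabilizing form satisfies $d\lambda=c\,\omega$ near it, for a constant $c\ne0$. A hypersurface is *degenerate* if the linearized return map of some closed characteristic, possibly iterated, has eigenvalue 1.

### Previous results

* Cieliebak, Frauenfelder and Paternain [CFP] constructed a stable hypersurface with a neighbourhood in which the unstable hypersurfaces contain an open dense set. The ambient 6-manifold is a collar of the unit tangent bundle of a hyperbolic 3-manifold. The proof needs a globally Anosov flow and $[\omega]\neq0$.
* Cardona [C] showed that in dimension four every stable hypersurface is stably isotopic to a $C^0$-close one near which the unstable hypersurfaces are *residual*.
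* Cardona and Gironella [CG, Theorem 1] showed that if $\dim W\ge8$, every hypersurface is isotopic to a $C^0$-close one that is not a $C^3$-limit of stable hypersurfaces. They leave dimensions four and six open. Their theorem does not address neighbourhoods of stable hypersurfaces.
* Cieliebak and Volkov [CV] in dimension three, and [CG, Theorem 2] in higher dimensions, found *pairs* $(\lambda,\omega)$ that are not $C^2$-limits of nondegenerate stable pairs. As [CG] point out, this does not give the corresponding statement for hypersurfaces, where the stabilizing form is uncontrolled. Whether stable hypersurfaces can be approximated by nondegenerate stable ones is the question motivating [CFP]. It is listed as open in [C].

### New results

**Theorem A.** *Let $\dim W\ge6$, let $M\subset W$ be a hypersurface, and let $O\subset W$ be a neighbourhood of a point $p_0\in M$. There are a hypersurface $M'$, obtained from $M$ by an isotopy supported in $O$, and a $C^2$-neighbourhood $\mathcal U$ of $M'$ such that:*

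*(a) $\mathcal U$ has a $C^2$-open, $C^\infty$-dense subset consisting of unstable hypersurfaces.*

*(b) Every stable hypersurface in $\mathcal U$ contains a 2-torus foliated by closed characteristics, and is degenerate.*

*(c) If $M$ is stable and $p_0$ is a contact point, then $M'$ and the isotopy can be chosen stable.*

Taking $M$ to be a round sphere in a Darboux chart gives the theorem of [CFP] in every symplectic manifold of dimension at least six, including $\mathbb R^6$. Part (a) settles the six-dimensional problem of [CG], and improves their $C^3$ to $C^2$ in all higher dimensions. Parts (b) and (c) answer the approximation question negatively in dimensions at least six.

The proof also removes the condition on the stabilizing form from [CG, Theorem 2]. Recall that a *Hamiltonian structure* is a closed 2-form with one-dimensional kernel.

**Corollary B.** *On a closed manifold of dimension at least five, every stable Hamiltonian structure with a contact point is stably homotopic, within its cohomology class, to one, $\omega'$, with the following property: every stabilizable Hamiltonian structure $C^1$-close to $\omega'$ is degenerate.*

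The next result shows that the dimension bound is sharp.

**Theorem C.** *If $\dim W=4$, every $C^\infty$-neighbourhood of a stable hypersurface contains a nonempty $C^\infty$-open set in which stable hypersurfaces are dense.*

Thus **a symplectic manifold of dimension $2n\geq4$ contains a hypersurface as in [CFP] if and only if $n\ge3$.** Theorem C is a complement built from known techniques: the KAM splittings of Cardona, Edtmair and Prasad [CEP], and the structure theory of [CV]. We do not decide whether stable hypersurfaces are dense in $\mathbb R^4$.

### Method

We build a stable sphere containing three normally hyperbolic 3-manifolds $N_+,N_-,N_0$. The flows on $N_\pm$ are Anosov. On any nearby stable hypersurface, this forces the ratio $d\lambda/\omega$ to be a positive constant on $N_+$ and a negative constant on $N_-$. Heteroclinic orbits carry both values to $N_0$. The intermediate level sets in $N_0$ give common invariant circles of two annulus maps, and typically no such circles exist.

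Normally hyperbolic Anosov submanifolds were first used to obstruct stability in [CG]. One of our annulus maps is the scattering map of [DLS]. Destroying common invariant circles is an idea from Arnold diffusion [Mo, GT].

## 2. Tools

On $\mathbb R^{2k}$ put $\lambda_0=\frac12\sum(x_i\,dy_i-y_i\,dx_i)$ and $\Omega=d\lambda_0$. Let $Y$ be the radial Liouville field. Our convention is $i_{X_H}\Omega=-dH$, so $\lambda_0(X_H)=dH(Y)$. The flow of $X$ is written $X^t$.

### 2.1. Saddle manifolds

Call a closed invariant submanifold $N\subset\Sigma$ a *saddle manifold* if there is a continuous invariant splitting $T\Sigma|_N=TN\oplus E^s\oplus E^u$, with $E^s,E^u$ of equal rank $m\ge1$, such that for $t\geq0$
$$\|DX^{\pm t}|_{TN}\|\le Ce^{\nu t},\qquad \|DX^t|_{E^s}\|,\ \|DX^{-t}|_{E^u}\|\le Ce^{-\mu t},\qquad \mu>4\nu>0 .$$

We use the following facts from [HPS, Theorem 4.1], applied with $r=4$ for smoothness and $r=1$ for persistence.

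* $N$ and its stable and unstable manifolds $W^s(N)$, $W^u(N)$ are $C^4$.
* $W^s(N)$ is fibred by strong stable leaves $W^{ss}$, which vary continuously in $C^1$. The projection $\pi^s:W^s(N)\to N$ is continuous, commutes with the flow, and satisfies $\operatorname{dist}(X^tp,X^t\pi^sp)\to0$ as $t\to\infty$. The same holds for $W^u(N)$ in backward time.
* $N$ has a locally unique continuation under $C^1$-small perturbations of $X$. It varies continuously in $C^1$, as do compact pieces of $W^{s,u}(N)$ and of the strong leaves. The projections vary continuously in $C^0$.

The rate inequalities are open. So for smooth, $C^1$-close vector fields the continuation is again a saddle manifold, and in particular is $C^4$.

**Lemma 1.** *Let $N$ be a saddle manifold.*

*(i) The kernel of $\omega|_{W^s(N)}$ is $\mathbb RX\oplus TW^{ss}$. It integrates to a $C^3$ foliation whose holonomy preserves $\omega$.*

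*(ii) If $\dim N=3$ and $\lambda$ is a stabilizing form, there is a flow-invariant $C^3$ function $f_N$ on $N$ such that $d\lambda=(f_N\circ\pi^s)\,\omega$ on $W^s(N)$.*

*The same statements hold for $W^u(N)$, with the same function $f_N$.*

*Proof.* Let $v\in T_pW^{ss}$ and $w\in T_pW^s$. These invariant bundles are continuous near $N$. Hence $|DX^tv|\,|DX^tw|=O(e^{(\nu-\mu+\varepsilon)t})$ for every $\varepsilon>0$. So every continuous invariant 2-form on $\Sigma$ vanishes on $(v,w)$. This applies to $\omega$ and to $d\lambda$.

Since $W^s$ has codimension $m$, its $\omega$-orthogonal has dimension $m+1$. It therefore equals $\mathbb RX\oplus TW^{ss}$. The rest of (i) holds for any closed $C^3$ two-form of constant rank.

In (ii), both forms descend to the rank two bundle $TW^s/(\mathbb RX\oplus TW^{ss})$, on which $\omega$ is nondegenerate. So $d\lambda=F\omega$ on $W^s$, with $F$ invariant and $C^3$. Put $f_N=F|_N$, which is the ratio of $d\lambda|_N$ to $\omega|_N$. Then
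$$F(p)-F(\pi^sp)=F(X^tp)-F(X^t\pi^sp)\to0. \qquad\square$$

Let $N,N'$ be saddle manifolds of equal dimension, possibly with $N=N'$. A point $p\in W^u(N)\cap W^s(N')$ outside $N\cup N'$ is a *regular connection* if the intersection is transverse at $p$ and the kernel of $\omega$ on $T_pW^u\cap T_pW^s$ is $\mathbb RX$.

Regular connections persist under $C^1$-small perturbations of $\omega$. If $\dim N=3$ and $\Sigma$ is stable, evaluating $d\lambda$ on $T_pW^u\cap T_pW^s$ gives
$$f_N(\pi^up)=f_{N'}(\pi^sp).\tag{1}$$

### 2.2. Modifying a hypersurface

**Lemma 2.** *Let $S\times[0,1]\subset\Sigma$ be a flow box over a transversal $S$, and let $G_1,\dots,G_k\in C_c^\infty(S)$. For small $\tau\in\mathbb R^k$ there is a smooth family $\Sigma_\tau$, with $\Sigma_0=\Sigma$ and unchanged outside the box, whose holonomy across the box is the time-one map of the Hamiltonian $\sum\tau_jG_j$.*

*Proof.* By the coisotropic neighbourhood theorem, near the box we have $\Omega=\omega|_S+dr\wedge dt$ and $\Sigma=\{r=0\}$. Take the graph $r=-\chi(t)\sum\tau_jG_j$, where $\chi\in C_c^\infty(0,1)$ has integral 1. $\square$

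Now let $\Sigma\subset\mathbb R^{2k}$. Let $V\subset\Sigma$ be a connected open set on which $\alpha(X)>0$, where $\alpha=\lambda_0|_V$ or $\alpha=-\lambda_0|_V$. Then $Y$ is transverse to $V$, and $\alpha$ is a contact form whose Reeb field is a positive multiple of $X$.

For $v\in C^\infty_c(V)$, moving $p$ to $e^{v(p)/2}p$ replaces $\alpha$ by $e^v\alpha$. If $v$ is supported in a fixed compact set and is sufficiently $C^0$-small, the functions $tv$, $0\le t\le1$, define an isotopy of embedded hypersurfaces. We call this a *radial modification in $V$*. If $\Sigma$ has a stabilizing form $\lambda$ equal to $\alpha$ on $V$, the forms $e^{tv}\lambda$ make this isotopy stable.

**Lemma 3.** *Suppose $\dim V=2m+3\ge5$. A radial modification in any prescribed ball of $V$ creates in that ball a 3-dimensional saddle manifold of the Reeb flow, on which the flow is transitive and Anosov.*

*Proof.* Let $Q$ be a closed orientable hyperbolic surface. It has a Legendrian embedding in standard $\mathbb R^5$, as every closed orientable surface does (see [EES]). A neighbourhood of it is strictly contactomorphic to a neighbourhood of the zero section in $T^*Q\times\mathbb R$ [G, Theorem 6.2.2]. This contains the contact submanifold $N=\{|p|=\varepsilon\}\times\{0\}$.

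Include $\mathbb R^5$ in $\mathbb R^{2m+3}$, and use a contact dilation to move $N$ into a Darboux chart for $\alpha$ in the given ball. The Reeb field $R_N$ of $\alpha_N=\alpha|_N$ generates the geodesic flow of $Q$, up to a constant time change.

The symplectic normal bundle of $N$ in $T^*Q\times\mathbb R$ has rank two and a nowhere zero section. Hence the symplectic normal bundle in $V$ is trivial. By the contact neighbourhood theorem [G, Theorem 2.5.15], near $N=N\times\{0\}\subset N\times\mathbb R^{2m}$ we have
$$\alpha=e^u(\alpha_N+\lambda_0),\qquad u|_N=0.$$

Fix a large $\kappa$. Let $v$ be $-u-\log(1+\kappa\,x\cdot y)$, cut off to a very thin neighbourhood of $N$. Then $v$ is $C^0$-small, and near $N$
$$e^v\alpha=\frac{\alpha_N+\lambda_0}{1+\kappa\,x\cdot y}.$$
The field $R_N+\kappa(-x\cdot\partial_x+y\cdot\partial_y)$ preserves this form and evaluates to 1 on it. So it is the Reeb field, and $N$ is a saddle manifold for large $\kappa$. $\square$

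**Lemma 4.** *Suppose $\dim V\ge3$. Let $N,N'$ be saddle manifolds of equal dimension. Let $Z\supset N\cup N'$ be a closed invariant set covered by finitely many immersed submanifolds of codimension at least two. Let $a\in W^u(N)$ and $b\in W^s(N')$ lie in $V\setminus Z$. Then radial modifications supported in $V\setminus Z$ create a regular connection $p$ from $N$ to $N'$, with $\pi^s(p)$ on the orbit of $\pi^s(b)$.*

*Proof.* We first put $a$ and $b$ on one orbit, if they are not on one already. Choose an arc $c$ in $V$ from $a$ to $b$ that satisfies $\alpha(\dot c)=1$ and follows the Reeb flow near its ends. This is possible because any path can be $C^0$-approximated, relative to its ends, by a positively transverse one.

By general position, we may assume that $c$ is embedded and that its interior avoids $Z$, the backward orbit of $a$, and the forward orbit of $b$. The union of these three sets is closed.

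Choose $v$ with $v=0$ and $dv=i_{\dot c}d\alpha$ along $c$. These conditions are compatible because $d\alpha(\dot c,\dot c)=0$. The prescribed differential vanishes near the ends. So $v$ can be supported in an arbitrarily thin neighbourhood of an interior subarc, and is then $C^0$-small. Along $c$,
$$i_{\dot c}\,d(e^v\alpha)=dv(\dot c)\,\alpha-dv+i_{\dot c}d\alpha=0.$$
Thus $c$ becomes a characteristic, while the two half-orbits are unchanged.

Now take a point $p\in V\setminus Z$ of the connecting orbit. In $T_p\Sigma/\mathbb RX$, the spaces $TW^u$ and $TW^s$ give coisotropic subspaces with $m$-dimensional kernels $K^u$ and $K^s$. The connection is regular if $\omega$ pairs $K^u$ and $K^s$ nondegenerately.

The symplectic matrices $g$ for which $gK^u$ and $K^s$ are so paired form the complement of a proper analytic subset. So they accumulate at the identity. Insert such a $g$ by Lemma 2, using a Hamiltonian that is quadratic near $p$ and a small box that the orbit crosses only once. This $C^\infty$-small perturbation is again a radial modification. $\square$

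### 2.3. Interpolating stabilizing forms

The next lemma is a version of the interpolation in [CV, §3]. Let $\alpha$ be a contact form on $P$ with Reeb field $R_P$. We allow $P=S^1$. On $P\times S^1\times(\text{interval})$, with coordinates $(p,\theta,I)$, consider
$$\omega=d\big(\varphi(I)\alpha+I\,d\theta\big),\qquad X=R_P-\varphi'(I)\,\partial_\theta.\tag{2}$$

**Lemma 5.** *Suppose $\varphi''\ne0$ on the interval. Then stabilizing forms of type $g(I)\alpha+k(I)d\theta$, given near the two ends, extend to a stabilizing form over the whole interval.*

*Proof.* Such a form is stabilizing exactly when $g'=\varphi'k'$ and $T:=g-\varphi'k>0$. In that case $T'=-\varphi''k$. Conversely, every positive function $T$ gives a stabilizing form through $k=-T'/\varphi''$ and $g=T+\varphi'k$. So it suffices to extend $T$ as a positive function. $\square$

## 3. A stable model sphere

Let $n=m+2\geq3$. Write points of $\mathbb R^{2n}$ as $(z,\zeta)$, where
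$$z=\sqrt{2I}\,e^{i\theta}\in\mathbb C,\qquad \zeta=(z',w)\in\mathbb C\times\mathbb R^{2m},\qquad w=(x,y).$$
Put $J_0(\zeta)=\frac12|z'|^2+x\cdot y$.

**Step 1: a homoclinic orbit.** Choose a smooth positive function $J$ on $\{\zeta\ne0\}$ that is homogeneous of degree two and equals $J_0$ on a conical neighbourhood of $\{w=0\}$. The sphere $P=\{J=1\}$ has contact form $\alpha=\lambda_0|_P$ and Reeb field $X_J$. It contains the hyperbolic closed orbit $\gamma(t)=(\sqrt2e^{it},0)$.

Apply Lemma 4 with $N=N'=Z=\gamma$, and redefine $J$ by the new sphere. We may thus assume that $\gamma$ has a transverse homoclinic orbit $h(t)$.

To smooth $J$ at the origin, put $\tilde J=\chi J_0+(1-\chi)J$. Here $\chi=\chi(|\zeta|/\varepsilon)$ equals 1 near the origin and is supported in $\{|\zeta|<\varepsilon\}$. Then $\tilde J=J_0$ near $\{w=0\}$. Both $\tilde J$ and $d\tilde J(Y)$ are $O(\varepsilon^2)$ on $\{|\zeta|\le\varepsilon\}$.

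**Step 2: a folded sphere.** Let $\varphi_0(I)=(1+I)(7-I)/16$. Choose $\varphi$, equal to $\varphi_0$ outside a compact subset of $(1,2)$, such that on $[1,2]$:

* $\varphi'>0$ everywhere and $\varphi'>1$ somewhere;
* $\varphi(I)/I$ is a Morse function.

For $t\in[0,1]$ set
$$\varphi_t=(1-t)\varphi_0+t\varphi,\qquad D_t=\varphi_t-I\varphi_t',\qquad H_t=\tilde J-\varphi_t(I),\qquad \Sigma^t=\{H_t=0\}.$$

On $\Sigma^t\cap\{|\zeta|\ge\varepsilon\}$ we have $d_\zeta H_t\neq0$ and $dH_t(Y)=D_t(I)$. On $\Sigma^t\cap\{|\zeta|\le\varepsilon\}$, for small $\varepsilon$, the value of $I$ is close to 7 and $dH_t(Y)$ is close to $7/2$. So the $\Sigma^t$ form an isotopy of closed hypersurfaces. Since $D_0=(7+I^2)/16>0$, the hypersurface $\Sigma^0$ is a star-shaped sphere.

The part $\{0<I<3\}$ of $\Sigma^t$ is parametrized by
$$(p,\theta,I)\mapsto\big(\sqrt{2I}e^{i\theta},\sqrt{\varphi_t(I)}\,p\big),\qquad p\in P.$$
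There $\lambda_0=\varphi_t\alpha+I\,d\theta$, and $\omega$ and $X=X_{H_t}$ have the form (2).

The isotopy is stable. Use $\lambda_0$ outside $\{1/2<I<5/2\}$. On $\{1\le I\le2\}$ use $\lambda_0-K\,d\theta$, with the constant $K$ so large that $D_t+K\varphi_t'>0$ for all $t$. On the two remaining intervals $\varphi_t''=-1/8$, so Lemma 5 applies.

The function $D=D_1=-I^2(\varphi/I)'$ has only simple zeros. It is negative somewhere, because $\varphi<1$ on $[1,2]$. Let $I_0$ be its first zero. As $D'=-I\varphi''$, we have $\varphi''(I_0)>0$. Also $\varphi'(I_0)=\varphi(I_0)/I_0\in(0,1)$. Fix $\delta>0$ such that
$$\varphi''>0\quad\text{and}\quad0<\varphi'<1\qquad\text{on }[I_0-6\delta,I_0+6\delta]\subset(1,2).\tag{3}$$

Define connected invariant open subsets of $\Sigma^1$ by
$$V_+=\{I_0-6\delta<I<I_0-\delta\},\qquad V_-=\{I_0+\delta<I<I_0+6\delta\}.$$
Then $\pm\lambda_0(X)>0$ on $V_\pm$.

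Applying Lemma 5 on tiny intervals around the zeros of $D$ gives a second stabilizing form on $\Sigma^1$, equal to $\pm\lambda_0$ on $V_\pm$. It is joined to the first one by linear interpolation. So radial modifications in $V_\pm$ continue our stable isotopy.

**Step 3: three saddle manifolds.** Let $N_0=\Sigma^1\cap\{w=0\}$. Near $N_0$ the flow is
$$(z,z',x,y)\mapsto(e^{-i\varphi'(I)t}z,\ e^{it}z',\ e^{-t}x,\ e^ty).$$
Its derivative along $N_0$ grows at most linearly, so $N_0$ is a saddle manifold. The set
$$Z=N_0\cup\big(h(\mathbb R)\times S^1\times[I_0-6\delta,I_0+6\delta]\big)$$
is closed, invariant and 3-dimensional.

By Lemma 3, create Anosov saddle manifolds $N_\pm$ in small balls of $V_\pm\setminus Z$. We normalize $X$ to be the Reeb field of $\pm\lambda_0$ near $N_\pm$, and keep $X=X_{H_1}$ near $Z$.

Choose $I_+\in(I_0-2\delta,I_0-\delta)$ and $I_-\in(I_0+\delta,I_0+2\delta)$ with $\varphi'(I_\pm)$ irrational. Apply Lemma 4 in each $V_\pm$, avoiding $Z\cup N_+\cup N_-$. For $a$ take a point of $W^u(N_\pm)\setminus N_\pm$ near $N_\pm$. For $b$ take $(b',0,I_\pm)$, where $b'$ lies in the local stable manifold of $\gamma$, very near $\gamma$, and outside $\gamma\cup h(\mathbb R)$.

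We obtain regular connections $p_\pm$ from $N_\pm$ to $N_0$, with $\pi^s(p_\pm)\in\{I=I_\pm\}$. The two constructions do not interfere, because $V_+$ and $V_-$ remain disjoint and invariant.

The resulting stable sphere is the *model*. We keep on it the coordinates of $\Sigma^1$. Its *core* is the compact invariant set $N_0\cup\{|I-I_0|\le6\delta\}$.

## 4. Inserting the model into $M$

Choose a Darboux ball in $O$ around $p_0$ in which $M$ is a hyperplane. Translate the origin to a nearby point off this hyperplane. Then $Y$ is transverse to $M$ in the ball. For a small open disc $M_0\subset M$ around $p_0$, the cone from the origin to $M_0$ lies in $O$ and meets $M$ only in $M_0$.

Under the hypothesis of (c), we first arrange that the stabilizing form equals $\lambda_0$ on $M_0$. Rescale $\lambda$, reversing $X$ if necessary, so that $d\lambda=\omega$ near $p_0$. Put the origin on the side of $M$ for which $\lambda_0(X)>0$.

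Take flow box coordinates $(t,u)$ centred at $p_0$, with $X=\partial_t$ and $\lambda(X)=1$. Then $\lambda_0|_M-\lambda=dg$, where $g(0,0)=0$ and $\partial_tg>-1$. Choose a cutoff $\chi_1(t)\in[0,1]$ with $|t\chi_1'(t)|$ uniformly small. Since $g(t,0)=O(t)$, we have $\partial_t(\chi_1g)>-1$ for $u$ near 0. For a cutoff $\chi_2(u)\in[0,1]$ with small support, the form $\lambda+d(\chi_1\chi_2g)$ is stabilizing and equals $\lambda_0$ near $p_0$. Shrink $M_0$ accordingly.

We return to the general case. Let $\pi:\mathbb R^{2n}\setminus\{0\}\to S^{2n-1}$ be radial projection. Denote by $(\hat\Sigma_t,\hat\lambda_t)$ the whole stable isotopy of §3, from $\Sigma^0$ to the model. Put
$$E=\pi\Big(N_0\cup\bigcup_t\big(\hat\Sigma_t\cap\{I\ge1/4\}\big)\Big).$$
This compact set misses any point $e$ of the sphere with $z=0$ and $w\neq0$. Over the complement of $E$ we have $\hat\Sigma_t=\Sigma^0$ and $\hat\lambda_t=\lambda_0$.

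There is a coorientation-preserving contactomorphism $\psi$ of $S^{2n-1}$ with $\psi(E)\subset\pi(M_0)$. Indeed, take a high iterate of a loxodromic automorphism of the complex unit ball, with repelling point $e$ and attracting point in $\pi(M_0)$.

Lift $\psi$ to a homogeneous diffeomorphism of $\mathbb R^{2n}\setminus\{0\}$ preserving $\lambda_0$, and compose with multiplication by a small $s>0$. The resulting map $\Psi$ satisfies $\Psi^*\lambda_0=s^2\lambda_0$. It sends every $\hat\Sigma_t$ into a small ball about the origin that is disjoint from $M$.

Deform $M_0$ through radial graphs inside the cone, with compact support, until it agrees with $\Psi(\Sigma^0)$ over a neighbourhood of $\psi(E)$. Then follow the isotopy $\Psi(\hat\Sigma_t)$ over that neighbourhood. Call the result $M'$. It contains a neighbourhood of the core, with $\lambda_0$ and $\omega$ multiplied by a positive constant, which we ignore.

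In case (c), the form $\lambda_0$ stabilizes the radial graphs and $s^2\Psi_*\hat\lambda_t$ stabilizes the second part of the isotopy. These forms agree with the given one near $\partial M_0$. This proves **Theorem A(c)**.

## 5. Hypersurfaces near $M'$

Identify hypersurfaces $\Sigma$ near $M'$ with $M'$ by a fixed tubular projection. If $\Sigma$ is $C^2$-close to $M'$, its form $\omega$ and its suitably normalized field $X$ are $C^1$-close to those of $M'$.

We take a small $C^2$-open neighbourhood $\mathcal U$ of $M'$ and shrink it finitely many times. None of these choices depends on a stabilizing form. We write $N_0,N_\pm$ also for the continuations of the saddle manifolds.

### 5.1. Two annulus maps

Put $A_r=\{(\theta,I):|I-I_0|<r\delta\}$. The coordinates $(\theta,I)$ identify $A_6$ with part of the section $N_0\cap\{\arg z'=0\}$, on which $\omega$ is an area form. The return map $R$, defined on $A_5$, is area-preserving and $C^1$-close to
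$$(\theta,I)\mapsto(\theta-2\pi\varphi'(I),I).$$
Let $\ell=\{0\}\times[I_0-2\delta,I_0+2\delta]$. By (3),
$$\partial_I(\theta\circ R)<0,\qquad R(\ell)\cap\ell=\emptyset.\tag{4}$$

To define the second map, take a small disc $\Delta\subset P$ transverse to the flow at $h(0)$, and put $S=\Delta\times A_6$. Let $\Delta^u,\Delta^s\subset\Delta$ be small $m$-discs in $W^u(\gamma)$ and $W^s(\gamma)$ that meet transversally, only at $h(0)$.

The modifications in Step 3 were supported away from $Z$. So, for small discs, in the model we have
$$L^{u,s}:=\Delta^{u,s}\times A_5\subset W^{u,s}(N_0)\cap S.$$
For $\Sigma\in\mathcal U$, let $L^{u,s}\subset S$ be the $C^1$-close continuations of these pieces. They have dimension $m+2$, and $\dim S=2m+2$. Their intersection $\Gamma$ is an annulus $C^1$-close to $\{h(0)\}\times A_5$. In the model $\omega|_\Gamma=dI\wedge d\theta$, so every point of $\Gamma$ is a regular connection from $N_0$ to itself.

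Define $q^{u,s}:L^{u,s}\to A_6$ by applying $\pi^{u,s}$ and then flowing to the section, with a continuous choice of flow time. In the model, if $\pi^{u,s}(p)=\gamma(t^{u,s}(p))$, then
$$q^{u,s}(p,\theta,I)=(\theta+t^{u,s}(p)\,\varphi'(I),\ I).$$
For $\Sigma\in\mathcal U$ the maps $q^{u,s}$ are $C^0$-close to these.

Each point is joined to its image by a continuously varying path in a leaf of the foliation of Lemma 1(i). Both $L^{u,s}$ and $A_6$ are transverse to that foliation, and $A_6$ has complementary dimension. Hence $q^{u,s}$ are locally holonomy projections. They are therefore $C^3$ submersions, and $(q^{u,s})^*\omega=\omega|_{L^{u,s}}$.

In particular, $q^u|_\Gamma$ and $q^s|_\Gamma$ are orientation-preserving local diffeomorphisms, $C^0$-close to diffeomorphisms preserving $I$. By degree theory, each point of $\overline{A_4}$ has exactly one preimage under each of them. So
$$\sigma=q^s\circ(q^u|_\Gamma)^{-1}:\overline{A_3}\to A_4$$
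is an area-preserving $C^3$ embedding.

Both $R$ and $\sigma$ are homotopic to the inclusion. They change $I$ by an arbitrarily small amount if $\mathcal U$ is small. They depend continuously in $C^0$ on $\Sigma\in\mathcal U$, where $\mathcal U$ has the $C^2$ topology.

### 5.2. What stability forces

Call a circle in the annulus *essential* if it is not contractible.

**Proposition 6.** *Let $\Sigma\in\mathcal U$ have a stabilizing form $\lambda$, and let $f$ be the restriction of $f_{N_0}$ to the section. Then $A_2$ contains an annulus foliated by essential regular level circles of $f$. Each of these circles is invariant under $R$ and $\sigma$, and on each of them both maps are time maps of the Hamiltonian flow of $f$.*

*Proof.* We have $f\circ R=f$ by flow invariance, and $f\circ\sigma=f$ by (1).

*Signs on $N_\pm$.* The vector field on $N_\pm$ is $C^1$-close to a transitive Anosov field. By structural stability its flow is transitive. Hence $f_{N_\pm}$ is a constant $c_\pm$, and $\lambda-c_\pm\lambda_0$ is closed on $N_\pm$. Orient $N_\pm$ by $\lambda\wedge\omega$. Since $\omega=d\lambda_0$ there, Stokes' theorem gives
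$$0<\int_{N_\pm}\lambda\wedge\omega=c_\pm\int_{N_\pm}\lambda_0\wedge\omega=c_\pm\int_{N_\pm}\frac{\lambda_0(X)}{\lambda(X)}\,\lambda\wedge\omega.$$
As $\pm\lambda_0(X)>0$ on $N_\pm$, we conclude that $c_+>0>c_-$.

*Transport to $N_0$.* In the model, move $p_\pm$ along its orbit so that $\pi^s(p_\pm)$ lies in the section. Take a small 2-disc through $p_\pm$ in $W^u(N_\pm)\cap W^s(N_0)$, transverse to $X$. The form $\omega$ is nondegenerate on it. So, as in §5.1, projection to the section maps it diffeomorphically onto a neighbourhood of a closed disc $B_\pm$ centred on $\{I=I_\pm\}$.

The model return map is an irrational rotation on this circle. So finitely many iterates of $\operatorname{int}B_\pm$ cover a closed strip $\{|I-I_\pm|\le\eta\}$, for some small $\eta>0$.

These properties persist for $\Sigma\in\mathcal U$. The 2-disc continues to a disc of regular connections. Its projection still covers $B_\pm$, by degree theory. The same finitely many iterates of $B_\pm$ still cover the strip. By (1) and $f\circ R=f$,
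$$f=c_\pm\quad\text{on }\{|I-I_\pm|\le\eta\}.$$
We may also assume that $R$ and $\sigma$ change $I$ by less than $\eta$.

*Invariant circles.* Let $A'=\{I_+\le I\le I_-\}\subset A_2$. Since $f$ is $C^3$, Sard's theorem gives a regular value $c\in(c_-,c_+)$ of $f|_{A'}$. The level $\Lambda=A'\cap f^{-1}(c)$ is a finite union of circles and avoids both strips. It separates the two boundary circles of $A'$, so it has an essential component.

Let $g$ be $R$ or $\sigma$. Then $g(\Lambda)\subset A'$, hence $g(\Lambda)\subset\Lambda$. So $g$ permutes the finitely many essential components. These are linearly ordered from bottom to top. The map $g$ preserves this order, because it is an orientation-preserving embedding homotopic to the inclusion. Therefore it fixes each essential component.

The same argument applies to all values near $c$, which gives the foliated annulus. Finally, $g$ preserves $f$ and $\omega$, so it commutes with the Hamiltonian flow of $f$. Each circle is a single orbit of this flow, so $g$ acts on it as a time map. $\square$

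### 5.3. Proof of Theorem A(a)

Put
$$\mathcal G=\{\Sigma\in\mathcal U:\ R(\sigma(u))\ne\sigma(R(u))\text{ for all }u\in\ell\}.$$
This set is $C^2$-open. If $\Sigma$ is stable, then by Proposition 6 the maps $R$ and $\sigma$ commute on an essential circle in $A_2$. That circle meets $\ell$. So all members of $\mathcal G$ are unstable.

To prove density, fix $\Sigma\in\mathcal U$. Consider the flow box $X^{[-2\varepsilon,-\varepsilon]}(S)$. Choose $\varepsilon$, then the discs in §5.1, and then $\mathcal U$ sufficiently small. The box then avoids $N_0$ and the forward orbits of $L^s$, and the backward orbits of $L^u$ cross it exactly once. This holds because $h$ is injective and converges to $\gamma$ in both directions.

By (4), the compact sets $\Gamma_1=(q^u|_\Gamma)^{-1}(\ell)$ and $\Gamma_2=(q^u|_\Gamma)^{-1}(R\ell)$ are disjoint. Choose $G_1,\dots,G_k\in C_c^\infty(S\setminus\Gamma_2)$, supported near $\Gamma_1$, whose Hamiltonian fields span $TS$ along $\Gamma_1$. Let $\Phi_\tau$ be the time-one map of $\sum\tau_jG_j$. Insert it in the box by Lemma 2, obtaining $\Sigma_\tau$.

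This leaves $N_0$, $R$, $L^s$ and $q^s$ unchanged. It replaces $L^u$ by $\Phi_\tau(L^u)$ and $q^u$ by $q^u\circ\Phi_\tau^{-1}$. In particular, $\sigma$ is unchanged on $R(\ell)$.

Suppose $\tau$ is small and $\Sigma_\tau\notin\mathcal G$. Then $\Phi_\tau(a)=b$ for some pair $(a,b)$, with $a$ and $b$ near $\Gamma_1$, in the set
$$\mathcal Q=\{(a,b)\in L^u\times L^s:\ q^u(a)\in\ell,\ \ R(q^s(b))=\sigma(R(q^u(a)))\}.$$
Here all the maps are those of $\Sigma$. Since $q^u$ and $R\circ q^s$ are submersions, near $\Gamma_1\times\Gamma_1$ the set $\mathcal Q$ is a $C^1$ manifold with boundary, of dimension
$$(m+1)+(m+2)-2=2m+1.$$

For $a$ near $\Gamma_1$, the map $\tau\mapsto\Phi_\tau(a)$ is a submersion near $\tau=0$. So the relevant triples $(\tau,a,b)$ with $\Phi_\tau(a)=b$ form a $C^1$ manifold with boundary, of dimension
$$k+(2m+1)-(2m+2)=k-1.$$
Its projection to $\mathbb R^k$ has measure zero. Hence $\Sigma_\tau\in\mathcal G$ for almost every small $\tau$. Since $\Sigma_\tau\to\Sigma$ in $C^\infty$ as $\tau\to0$, the set $\mathcal G$ is $C^\infty$-dense in $\mathcal U$. $\square$

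### 5.4. Proofs of Theorem A(b) and Corollary B

Let $\Sigma\in\mathcal U$ be stable. On the annulus of Proposition 6 use coordinates $(\Theta,c)$, where $c=f$ and $\Theta\in\mathbb R/\mathbb Z$ is normalized time along the Hamiltonian flow of $f$. In these coordinates
$$R(\Theta,c)=(\Theta+\rho(c),c),$$
with $\rho$ continuous.

Suppose $\rho$ is constant. Then $DR$ preserves the frame $(\partial_\Theta,\partial_c)$. Along one of the circles, let $\beta$ be the angle of $\partial_I$ in this frame. The tangent of a simple essential curve has winding number zero relative to $(\partial_\theta,\partial_I)$, so $\beta$ lifts to a continuous real function.

The function $\beta\circ R-\beta$ is nonpositive at a maximum of $\beta$ and nonnegative at a minimum. So it vanishes somewhere. At that point $DR(\partial_I)$ is parallel to $\partial_I$, contradicting (4).

Thus $\rho$ is nonconstant and takes a rational value. The corresponding circle consists of periodic points of one period. Its flow-out is a torus of closed characteristics, and their linearized return maps have eigenvalue 1. This proves (b).

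For Corollary B, embed the given manifold $M$ as $\{r=0\}$ in $(M\times(-\varepsilon,\varepsilon),\,\omega+d(r\lambda))$ and apply Theorem A. Let $\omega'$ be the form induced on $M'$.

The proof of (b) used only two properties of a nearby hypersurface. Its 2-form is $C^1$-close to $\omega'$, and near $N_\pm$ this 2-form has a primitive $C^0$-close to $\lambda_0$. Each $N_\pm$ lies in a ball of $M'$, so by the Poincaré lemma the second property follows from the first. The proof therefore applies to every Hamiltonian structure $C^1$-close to $\omega'$. $\square$

## 6. Dimension four: proof of Theorem C

Let $\lambda$ stabilize the 3-manifold $\Sigma$. Then $d\lambda=f\omega$, where $f$ is a smooth first integral. Step 1 below follows [CV], and Step 2 follows the strategy of [CEP].

**Step 1: cutting $\Sigma$.** Fix $c\in f(\Sigma)$. Smooth functions $g$ that are constant near $c$ are uniformly dense among smooth functions on an interval containing $f(\Sigma)$. The linear map $g\mapsto[g(f)\omega]\in H^2(\Sigma;\mathbb R)$ is continuous in the uniform norm, as one sees by pairing with closed 1-forms. It has finite rank and sends the identity function to 0.

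After a correction in a fixed finite-dimensional subspace, we thus find functions $g_j$, each constant near $c$, such that $g_j\to\mathrm{id}$ uniformly and $[g_j(f)\omega]=0$. Hodge theory gives
$$(g_j(f)-f)\,\omega=d\mu_j,$$
with $\mu_j$ smooth and $\mu_j\to0$ in $W^{1,4}\subset C^0$. For large $j$, the form $\lambda+\mu_j$ is stabilizing, and its differential is a constant multiple of $\omega$ near $f^{-1}(c)$.

By compactness and Sard's theorem, finitely many regular levels of $f$ therefore cut $\Sigma$ into compact pieces with the following property. On a neighbourhood $O_i$ of each piece there is a 1-form $\lambda_i$ with
$$\lambda_i(X)>0,\qquad d\lambda_i=c_i\,\omega,\qquad c_i\in\mathbb R.\tag{5}$$
The cutting surfaces are invariant tori. There may be none.

After slightly shrinking the $O_i$, property (5) holds for all nearby hypersurfaces. Indeed, their forms are $\omega+d\eta$ with $\eta$ small, and we can use $\lambda_i+c_i\eta$.

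**Step 2: integrable bands.** On a collar of $\Sigma$ we have $\Omega=\omega+d(r\lambda)$, and the functions $r$ and $f$ Poisson commute. Near each cutting torus, the Liouville–Arnold theorem gives coordinates with
$$\Omega=dI\wedge d\theta+dJ\wedge dt,\qquad \Sigma=\{J=\varphi(I)\}.$$
Take these neighbourhoods so thin that their intersections with $\Sigma$ lie in both adjacent sets $O_i$. Perturb each $\varphi$ slightly in $C^\infty$, with compact support, so that at some point $\varphi''\ne0$ and $\varphi'$ is Diophantine. Call the result $\Sigma_1$.

We use the smooth twist theorem (see [B, H]). It says that an invariant circle of an integrable area-preserving map, with Diophantine rotation number and nonzero twist, persists under $C^\infty$-small exact perturbations. The perturbed circle is smooth, and the map on it is smoothly conjugate to the same rotation.

So $\Sigma_1$ has a $C^\infty$-neighbourhood $\mathcal V$, inside the prescribed neighbourhood of $\Sigma$, such that every $\Sigma'\in\mathcal V$ has a smooth invariant torus near and parallel to each cutting torus. The characteristic foliation on this torus is linear and Diophantine.

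Fix $\Sigma'\in\mathcal V$ and an integer $k\geq2$. Each such torus is Lagrangian. In a Weinstein neighbourhood, with new coordinates again called $(\theta,t,I,J)$,
$$\Sigma'=\{J+F(\theta,t,I)=0\},\qquad F=\rho I+O(I^2),$$
where $\rho$ is Diophantine.

For $j\ge2$, the time-one map of a Hamiltonian $s(\theta,t)I^j$ changes $F$ by $\pm(\partial_ts+\rho\,\partial_\theta s)I^j+O(I^{j+1})$. The operator $\partial_t+\rho\,\partial_\theta$ maps onto the smooth functions of mean zero. So, inductively, we can arrange that $F=F_k(I)+O(I^{k+1})$.

Removing the remainder with a cutoff at scale $|I|\sim\varepsilon$ changes $\Sigma'$ by $O(\varepsilon)$ in $C^k$. A further small change makes $F_k''(0)\neq0$. We obtain $\Sigma''$, arbitrarily $C^k$-close to $\Sigma'$, in which each cutting torus is replaced by a band of the form (2), with $P=S^1$, $\alpha=dt$ and nonzero twist.

**Step 3: gluing.** On each band of $\Sigma''$ we have two forms satisfying (5), one from each side. Let $\lambda_i$ be either of them. Its differential is $T^2$-invariant, so it differs from its $T^2$-average by an exact form. Thus
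$$\lambda_i=\bar\lambda_i+du,$$
where $\bar\lambda_i$ is a stabilizing form of the type in Lemma 5. The $dI$-term of the average has been absorbed in $du$.

For a cutoff $\chi(I)\in[0,1]$, the form $\lambda_i-d(\chi u)$ has the same differential as $\lambda_i$. Its value on $X$ is $(1-\chi)\lambda_i(X)+\chi\bar\lambda_i(X)>0$. So on each side of the band we can pass from $\lambda_i$ to $\bar\lambda_i$, and Lemma 5 joins the two invariant forms in the middle.

Hence $\Sigma''$ is stable. Since $k$ was arbitrary, stable hypersurfaces are $C^\infty$-dense in $\mathcal V$. $\square$
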